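# Seifert surfaces and smooth foliations of finite depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a norm-minimizing surface with no sphere or torus components in a closed irreducible 3-manifold, or a minimal genus Seifert surface of genus at least two, consists of leaves of a taut foliation which is both $C^\infty$ and of finite depth. Zero surgery on a genus one knot has such a foliation if the Alexander polynomial is non-trivial, and need not have one otherwise.

## §0. Introduction

All manifolds in this paper are oriented, and all foliations have codimension one and are transversely oriented. A foliation is *taut* if every leaf meets a closed transversal. A foliation of a manifold $W$ has *depth at most $d$* if there are closed unions of leaves
$$\emptyset=\Lambda_{-1}\subseteq\Lambda_0\subseteq\dots\subseteq\Lambda_d=W$$
such that each leaf in $\Lambda_k\setminus\Lambda_{k-1}$ is properly embedded in $W\setminus\Lambda_{k-1}$. For compact $W$ this is the usual notion: the leaves in $\Lambda_0$ are compact, and every other leaf accumulates only on leaves of smaller depth.

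Gabai [Ga1], [Ga3] proved that a surface minimizing the Thurston norm, such as a minimal genus Seifert surface, consists of leaves of a taut foliation. From a sutured manifold hierarchy of its complement he built two foliations. The first has finite depth, but is only guaranteed to be transversely $C^0$. The second is $C^\infty$ away from torus leaves, but has no bound on its depth.

When a Seifert surface is decomposable along disjoint disks, one gets a foliation of depth one [Ga2], and there is no need to choose between the two properties. But Brittenham [Br1] showed that even a free Seifert surface of minimal genus can fail to be disk decomposable. Depth one does not suffice for hyperbolic knots [Ko], [Br2], and Cantwell and Conlon [CC2] found knots of arbitrarily large depth.

Beyond depth one the two properties compete. In a $C^2$ foliation of finite depth, one leaf can spiral onto another only along a compact *juncture* [CC1]. In Gabai's first foliation, the junctures in general run out the ends of the earlier leaves. We show that the two properties can nevertheless be had together.

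**Theorem.**

**(a)** *Let $Y$ be a closed irreducible 3-manifold, and let $S\neq\emptyset$ be a norm-minimizing surface in $Y$ with no sphere or torus components. Then $S$ is a union of leaves of a $C^\infty$ taut foliation of finite depth.*

**(b)** *Let $S$ be a minimal genus Seifert surface for a knot $K\subset S^3$ of genus at least two. Then $S$ is a leaf of a $C^\infty$ taut foliation of finite depth of the exterior $X(K)$, which meets $\partial X(K)$ transversely in circles.*

**(c)** *If $K$ has genus at least two, or if $\Delta_K\neq1$, then $S^3_0(K)$ has a $C^\infty$ taut foliation of finite depth. Any minimal genus Seifert surface, capped off, can be taken to be a leaf.*

In particular, every closed hyperbolic 3-manifold with positive first Betti number has a smooth taut foliation of finite depth. In (a) and (b) the depth is at most twice the length of Gabai's hierarchy. For genus one knots, (c) provides smoothness along the torus leaf, which neither of Gabai's constructions does. The hypotheses on $K$ cannot be dropped, since (b) and (c) fail for untwisted doubles of hyperbolic knots (Proposition 7).

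The idea is to let a decomposing surface run into the ends of the earlier leaves, and then turn it back. A homological obstruction, one integer for each end, prevents this in general. We remove the obstruction by inserting an extra layer of leaves, spun from annuli far out in the ends, whose only purpose is to connect the ends to one another.

The hierarchies and the spinning operation are Gabai's, and the role of compact junctures was identified by Cantwell and Conlon. What we add is a way of making every juncture compact.

## §1. Building flanges

Our sutured manifolds $(M,\gamma)$ are compact, and $\gamma$ is a union of annuli. As in [Ga1], the transverse orientation points out of $M$ along $R_+$ and into $M$ along $R_-$. We write $M|T$ for the result of decomposing along a surface $T$, and use the same notation for cutting a surface along curves.

Some sutures may be designated *peripheral*; in the application, these are the ones lying in $\partial X(K)$. The others are *inner*.

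A *flange* for $M$ is a surface $Z$, not necessarily compact or connected, whose boundary consists of circles, together with an identification of the inner sutures with annuli $c\times I$, for finitely many components $c$ of $\partial Z$. We call
$$W=M\cup(Z\times I)$$
a *flanged manifold* with *core* $M$. Its horizontal boundary consists of
$$\partial_+W=R_+\cup (Z\times\{1\})\quad\text{and}\quad \partial_-W=R_-\cup (Z\times\{0\}).$$
The rest of $\partial W$ is a union of *vertical* annuli. The surfaces $Z\times\{t\}$ are *slices*. One should think of $W$ as the space between the leaves built so far.

A $C^\infty$ foliation of $W$ is *admissible* if the following hold.

- **(A1)** Each component of $\partial_\pm W$ is a leaf, with its given transverse orientation, and has a collar foliated as a product.
- **(A2)** The foliation meets the vertical boundary transversely, in circles.
- **(A3)** Outside a compact set, it is the foliation by slices.
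- **(A4)** Every closed leaf (compact, without boundary) is parallel, through leaves, to a component of $\partial_\pm W$.

This notion is unchanged if we alter the product structure on a compact set, or move a compact product piece from the core to the flange.

Let $T\subset M$ be a decomposing surface, possibly empty, which meets the inner sutures only in vertical arcs and the peripheral sutures only in circles. An *extension* of $T$ is a transversely oriented surface
$$T^*=T\cup(b\times I),$$
where $b$ is a **compact** properly embedded 1-manifold in $Z$, and $\partial b\times I$ is the union of those vertical arcs.

We now spin $T^*$. Call a component $L$ of $\partial_\pm W$ *active* if its juncture $j=T^*\cap L$ is non-empty, and let $W^\circ$ be $W$ with the active components removed. Give each active $L$ a thin collar $L\times[0,1]$, with coordinate $s$ vanishing on $L$, which $T^*$ meets in $j\times[0,1]$. Outside a compact set we take the collar lines to lie in $I$-fibers, and $s$ to depend only on $t$.

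Choose two smooth functions.

- The map $\theta:W\to\mathbb R/\mathbb Z$ is zero outside a thin product neighborhood of $T^*$. Across that neighborhood it runs once around the circle, with positive derivative in the direction of the transverse orientation. It is independent of $s$ in the collars, and $\theta^{-1}(1/2)=T^*$.
- The function $u:(0,1]\to[0,\infty)$ equals $e^{1/s}$ near $0$, vanishes near $1$, and has $u'<0$ wherever $u>0$.

Define $\Phi:W^\circ\to\mathbb R/\mathbb Z$ to be $\theta+u(s)$ in the collars of $\partial_+W$, to be $\theta-u(s)$ in the collars of $\partial_-W$, and to be $\theta$ elsewhere. Wherever $\Phi\neq0$, it is a submersion whose level sets meet the vertical boundary transversely in circles. Put
$$W'=\Phi^{-1}\big[-\tfrac13,\tfrac13\big].$$
We say that $W'$ is obtained by *spinning* $T^*$. Its horizontal boundary consists of $\Phi^{-1}(\pm\frac13)$ and the inactive components of $\partial_\pm W$.

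The *staircase* of an active component $L\subseteq\partial_+W$ is
$$\widehat L=\{(x,y)\in L\times\mathbb R:\ y\equiv\theta(x)\ \mathrm{mod}\ 1,\ \ y\le-\tfrac12\}.$$
For $L\subseteq\partial_-W$ we use $y\ge\frac12$ instead. The staircase is a half-infinite chain of copies of $L|j$, beginning at a copy of $j$. We pass from one copy to the next by crossing $j$ in the *outgoing* direction. This direction is against the transverse orientation on $\partial_+W$, and with it on $\partial_-W$. Each non-zero level set of $\Phi$ is a copy of $T^*$ with the staircases attached.

**Proposition 1.** *$W'$ is a flanged manifold with core $M|T$. Its flange $Z'$ is the union of $Z|b$ and the staircases. The positive side of $b$ is attached to the staircases of $\partial_+W$, and the negative side to those of $\partial_-W$. Outside a compact set, the slices are the old slices over $Z|b$, and the level sets of $\Phi$ over the staircases.*

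**Proof:** Send $(x,y,t)\in\widehat L\times[-\frac13,\frac13]$ to the point $(x,s)$ of the collar with $u(s)=|t-y|$. This is an embedding into $W'$, under which $\Phi=t$.

What remains of $W'$ is a copy of $W$ decomposed along $T^*$. The products $\widehat L\times[-\frac13,\frac13]$ are attached along the new sutures of this decomposition. These lie on the positive side of $T^*\cap\partial_+W$ and on the negative side of $T^*\cap\partial_-W$.

Now $W|T^*=(M|T)\cup((Z|b)\times I)$. In the second piece the new sutures run along the top edge of the positive copy of $b\times I$, and along the bottom edge of the negative copy. After changing the product structure near $b\times I$, they become the vertical faces over the two copies of $b$. So $(Z|b)\times I$ and the products over the staircases fit together to form $Z'\times I$, with a change of $I$-coordinate only near the compact gluing locus.

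The frontier of $Z'\times I$ is made of the pieces of the old inner sutures, together with the new pieces along $T\cap R_\pm$. These form exactly the inner sutures of $M|T$. ∎

## §2. Choosing the extensions

Call $W$ *ample* if every component of $Z$ has infinite genus, and every compact component of $\partial_\pm W$ has genus at least two. Call $W$ *linked* if, for each component $V$ of $R_+$, all of the inner sutures adjacent to $V$ are attached to the same component of $Z$.

Linking is what allows a decomposing surface to be extended. It can always be arranged without touching the core.

**Proposition 2.** *If $W$ is ample, then there is a union of vertical annuli $a\times I\subset Z\times I$ whose spinning produces an ample, linked manifold with the same core.*

**Proof:** Let $a$ consist of one non-separating simple closed curve in each component of $Z$ that is attached to $M$. Then $a\times I$ is an extension of the empty surface, so by Proposition 1 the core is unchanged.

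For each active $L$, the surface $L|j$ is connected and has infinite genus. The same is therefore true of $\widehat L$. The components of $Z|a$ have infinite genus too, and no new compact horizontal boundary component appears. So $W'$ is ample.

Suppose that $Z_1$ and $Z_2$ are components of $Z$ attached to sutures adjacent to $V$. Then $Z_1\times\{1\}$ and $Z_2\times\{1\}$ lie in the same component $L$ of $\partial_+W$. By Proposition 1, the connected surfaces $Z_1|a$ and $Z_2|a$ are both attached to the connected surface $\widehat L$. So they lie in one component of $Z'$. ∎

Call a decomposing surface $T\subset M$ *suitable* if:

- **(S1)** for each component $V$ of $R_\pm$, the intersection $T\cap V$ is a possibly empty family of parallel, coherently oriented, non-separating closed curves or arcs;
- **(S2)** $T$ meets the peripheral sutures only in circles;
- **(S3)** $T$ has no closed components, and any component whose boundary lies entirely in peripheral sutures has genus at least two.

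Condition (S1) says that $T$ is *well groomed* in Gabai's sense.

A suitable $T$ may have boundary circles in inner sutures. We push these up into $R_+$, where they become boundary-parallel curves whose transverse orientation points away from the suture. This does not change the sutured manifold $M|T$, and we assume it has been done. The outgoing direction across such a curve is then towards the suture.

**Proposition 3.** *If $W$ is ample and linked, and $T$ is suitable, then $T$ has an extension whose spinning produces an ample manifold. For this extension, no non-zero level set of $\Phi$ has a closed component.*

**Proof:** The vertical arcs of $T$ are paired by the arcs of $T\cap R_+$. Since $W$ is linked, the two members of each pair lie over the boundary of the same component of $Z$.

A connected surface of infinite genus contains a non-separating arc joining any two given boundary points. Cutting along this arc leaves a connected surface of infinite genus. So we can join the pairs, one at a time, by disjoint arcs whose union $b$ separates no component of $Z$.

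Each arc of $b\times\{1\}$ forms a closed curve with its partner in $T\cap R_+$. This curve is two-sided in $\partial_+W$, so the transverse orientation of $T$ extends over $b\times I$. This gives the extension $T^*$.

We claim that every component of every staircase $\widehat L$ has infinite genus.

Suppose first that $L$ is compact. Then it is a component of $R_\pm$ with no inner sutures, and $j$ is a family of parallel, coherent, non-separating curves. So $L|j$ consists of annuli and one piece of positive genus. Moving repeatedly in the outgoing direction, we see that each component of $\widehat L$ contains infinitely many copies of this piece.

Now suppose that $L$ is non-compact. A piece of $L|j$ that meets the flange contains a component of $Z|b$, and so has infinite genus. Any other piece lies in a component $V$ of $R_\pm$, and $V$ is adjacent to an inner suture.

By (S1), cutting $V$ along its parallel family leaves strips and one further piece, which meets every boundary circle of $V$. From a strip we reach that piece by outgoing crossings. From there we reach an inner suture, crossing only boundary-parallel curves, again in the outgoing direction. So each piece of $L|j$ is joined to a piece of infinite genus by a path with only outgoing crossings. Such a path lifts to $\widehat L$ from any starting point, which proves the claim.

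By Proposition 1, every component of $Z'$ now has infinite genus. A compact component of a non-zero level set of $\Phi$ can contain no component of a staircase. It is therefore a copy of a component of $T$ whose boundary is entirely peripheral. By (S3) it has non-empty boundary and genus at least two. ∎

## §3. Compact extensions imply smoothness

**Proposition 4.** *Let $W'$ be obtained from a flanged manifold $W$ by spinning an extension, and suppose that no non-zero level set of $\Phi$ has a closed component. If $W'$ has an admissible foliation of depth at most $d$, then $W$ has one of depth at most $d+1$.*

**Proof:** We first arrange that, near $\Phi^{-1}(\pm\frac13)$, the foliation of $W'$ consists of level sets of $\Phi$. By (A3) and Proposition 1, only finitely many components $L'$ of $\Phi^{-1}(\pm\frac13)$ need attention.

Let $\tau\ge0$ be the coordinate on a product-foliated collar of $L'$. Near $L'$, let $\phi\ge0$ be the distance from $\Phi$ to $\pm\frac13$. Outside a compact set the collar has finitely many components, on each of which $\tau$ and $\phi$ depend only on the slice coordinate. So for some $\epsilon>0$, the function $\phi$ is bounded and $\partial\phi/\partial\tau>0$ on $\{\tau\le\epsilon\}$.

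Let $C$ be an upper bound for $\phi$ there. Let $\rho(\tau)$ be a non-decreasing cutoff, equal to $0$ near $0$ and to $1$ near $\epsilon$. Then
$$h=(1-\rho)\phi+\rho\,(C+\tau)$$
has $\partial h/\partial\tau>0$. Refoliate $\{\tau\le\epsilon\}$ by the level sets of $h$. These are parallel copies of $L'$, and are slices outside a compact set. So admissibility and the depth bound are preserved.

Now foliate $W$ using:

- the given foliation on $W'$;
- the level sets of $\Phi$ on $E=\Phi^{-1}[\frac13,\frac23]$;
- the active boundary components.

The result is $C^\infty$ on $W^\circ$.

The compact set of (A3) is a compact subset of $W^\circ$, so it misses a neighborhood of each active $L$. On a smaller neighborhood, all leaves other than $L$ are level sets of $\Phi$. There the foliation, including $L$, is the kernel of
$$ds\ \mp\ s^2e^{-1/s}\,d\theta .$$
This form is $C^\infty$, and agrees with $ds$ to infinite order along $L$. We may therefore attach an external product-foliated collar to $L$, keeping the foliation $C^\infty$. After identifying the enlarged manifold with $W$ by a map that preserves slices outside a compact set, we have (A1).

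Condition (A2) holds on each piece. Over the complement of a large compact subset of $Z$ we have $\theta=0$, so $\Phi$ depends only on $t$, and the leaves in both $E$ and $W'$ are slices. This gives (A3).

There are no closed leaves in $E$. A closed leaf in $W'$ is parallel through leaves to a closed component of $\partial_\pm W'$, which must be an inactive component of $\partial_\pm W$. This gives (A4).

Finally, let $\Lambda'_k$ be the filtration of $W'$. Let $\Lambda_0$ be the union of the added collars, and put
$$\Lambda_{k+1}=\Lambda_0\cup E\cup\Lambda_k'\qquad(0\le k\le d).$$
Since $E$, $W'$ and the level sets of $\Phi$ are closed in $W^\circ$, this filtration exhibits depth at most $d+1$. ∎

**Proposition 5.** *Suppose that $W$ is ample, and that its core can be decomposed to a product sutured manifold by a sequence of $n$ suitable surfaces. Then $W$ has an admissible foliation of depth at most $2n$.*

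**Proof:** If $n=0$, choose the product structure on the core to agree with that of the flange along the sutures, and take the product foliation.

If $n>0$, apply Proposition 2, and then apply Proposition 3 to the first surface $T$. The result is ample and has core $M|T$, so by induction it has an admissible foliation of depth at most $2n-2$. Neither spinning has a closed component in a non-zero level set. Two applications of Proposition 4 finish the proof. ∎

We need three known results. The first two are Gabai's existence theorems for hierarchies.

**(G1)** [Ga1, Theorem 4.2] A connected taut sutured manifold with non-empty boundary can be decomposed to a product along connected surfaces, each having non-empty boundary and satisfying (S1).

**(G2)** [Ga3, Lemmas 3.6 and 5.1; see also LR, §3] Let $S$ be a minimal genus Seifert surface for $K$. Then $X(K)|S$ can be decomposed to a product along surfaces which satisfy (S1) and meet $\partial X(K)$ only in circles. The foliation that Gabai builds from this sequence is taut.

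**(T)** [CaC, Volume I, §6.3] Every non-compact leaf in a compact manifold meets a closed transversal. A foliation of a closed 3-manifold is taut unless some non-empty union of torus leaves, with their given orientations, is null-homologous.

**Proof of (a):** The sutured manifold $Y|S$ is taut. It has no sutures, and with the empty flange it is ample. There are no peripheral sutures at any stage, so the surfaces provided by (G1) for its components are suitable.

Proposition 5 gives an admissible foliation of finite depth. By (A1), it glues up along $S$ to a $C^\infty$ foliation of $Y$. By (A4) it has no torus leaves, so it is taut. ∎

**Proof of (b):** Let $M=X(K)|S$, with its suture peripheral and with the empty flange. This is ample. We must check (S3) for the surfaces of (G2).

A closed component would be a closed leaf of Gabai's taut foliation. This is impossible, since closed surfaces in $X(K)$ separate.

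A component with all of its boundary in $\partial X(K)$ is a connected, properly embedded surface, bounded by coherently oriented longitudes. Its homology class is non-zero, and therefore primitive. So it is a Seifert surface for $K$, and has genus at least two.

Now apply Proposition 5 and glue along $S$. By (A4), every compact leaf meets $\partial X(K)$, and so meets a meridian transverse to the boundary circles. By (T) the foliation is taut. ∎

Capping the boundary circles with meridian disks of the filling solid torus proves (c) for knots of genus at least two.

## §4. The genus one knots

The staircase of a torus consists of half-open annuli, so it provides no handles with which to begin. When $\Delta_K\neq1$ we will find the handles in the first decomposing surface instead. We use the fact that a large class in a face of the Thurston norm ball has a complement that is mostly a product; compare Agol [Ag] and Agol and Zhang [AZ].

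Let $K$ have genus one, with $\Delta_K\ne1$. Let $N$ be $S^3_0(K)$ cut open along a capped-off genus one Seifert surface, and write $\partial N=T_+\cup T_-$. By [Ga3], $N$ is irreducible and has incompressible boundary.

We have $H^1(N)\cong\mathbb Z^2$. In suitable bases, the restrictions to $H^1(T_+)$ and $H^1(T_-)$ are given by a Seifert matrix $A$ and its transpose. Since $\Delta_K\doteq(\det A)(t-1)^2+t$, we have $\det A\neq0$. So each of $T_+$ and $T_-$ carries the rational first homology of $N$, and every closed surface in $N$ is trivial in $H_2(N,\partial N)$.

If the Thurston norm of $N$ vanishes, then $N$ contains annuli of two different slopes running from $T_+$ to $T_-$. This forces $N\cong T^2\times I$, and then $S_0^3(K)$ is a torus bundle, for which (c) is clear. So assume that the norm does not vanish.

**Proposition 6.** *There is a connected norm-minimizing surface $F\subset N$, with one boundary circle on each of $T_\pm$, such that*
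$$N|F=M\cup(Z_1\times I).$$
*Here $Z_1$ is connected and has genus at least two, the product $Z_1\times I$ contains both sutures of $N|F$, and $M$ is a taut (or empty) sutured manifold, attached to $Z_1\times I$ along all of its sutures.*

**Proof:** Choose a basis of $H_2(N,\partial N)$ inside an open cone on which the norm is linear and positive. Represent it by incompressible norm-minimizing surfaces $F_1$ and $F_2$, with no closed components and with coherently oriented boundaries. Isotope them so that their boundaries meet minimally, and all circles of intersection are essential in both.

The intersection points on each torus all have the same sign. So each arc of $F_1\cap F_2$ runs from $T_+$ to $T_-$, and is essential too. The oriented sum $mF_1+nF_2$, for $m,n>0$, then has no sphere or disk components, and is norm-minimizing [Th].

There are arbitrarily large coprime $m,n$ for which this class restricts to a primitive class on both tori. Indeed, $A-A^T$ is unimodular, so $A$ has rank one modulo each prime $p$ dividing $\det A$. We need only avoid the kernels of $A$ and $A^T$, which account for at most two of the $p+1$ lines in $(\mathbb Z/p)^2$.

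For such $m,n$ the sum has one boundary circle on each torus. Discard its closed components, and call what remains $F$. It is connected, since neither circle is null-homologous in $N$.

Cut $F_1$ and $F_2$ along their intersection into *patches*. Between consecutive copies of a patch $\sigma$ lies a slab $\sigma\times I$ in $N|F$. Near a double curve the sum has $m+n$ sheets, with product regions between them. All but two sides of these regions continue into slabs.

These regions, the slabs, and a collar of $\partial N$ cut along $F$ together form a product $Z_0\times I\subset N|F$. Its frontier annuli are isotopic in $N$ to the sutures of $N$ split along $F_1\cup F_2$. So their number and their homology classes do not depend on $m$ and $n$. Let $Z_1$ be the union of the one or two components of $Z_0$ that meet $\partial N$.

If $Z_1$ has two components, then $\partial F\cap T_+$ is homologous in $N$ to a signed sum of distinct frontier curves. This leaves finitely many possibilities for its class in $H_1(N)$, and hence for $(m,n)$. So $Z_1$ is connected once $m$ and $n$ are large.

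To see that $Z_1$ has large genus, define the *index* of a patch $\sigma$ to be $\chi(\sigma)$ minus half the number of double arcs in its boundary. No patch has positive index, since all intersections are essential.

A patch that meets $\partial N$ has a double arc in its boundary. If its index is zero it is therefore a rectangle, and its neighbors also meet $\partial N$. If this were so for all such patches of $F_1$, then $F_1$ would be a union of annuli, although it has positive norm. So some patch of $F_1$ meets $\partial N$ and has negative index.

All $m-1$ slabs over this patch belong to $Z_1\times I$. Up to a bounded error, $\chi(Z_1)$ is the sum of the indices of its slabs, so $\chi(Z_1)\to-\infty$ as $m\to\infty$. Since $Z_1$ has a bounded number of boundary circles, its genus tends to infinity.

Finally, suppose that a frontier annulus of $Z_1\times I$ is compressible. Its boundary circles bound disks in the two copies of $F$. These disks lie outside $Z_1$, which is connected and contains $\partial F$. By irreducibility the annulus cuts off a copy of $D^2\times I$, which we add to $Z_1\times I$.

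The remaining frontier annuli are incompressible product annuli in the taut sutured manifold $N|F$. Decomposing along them preserves tautness [Ga1, Lemma 3.12], so the rest, $M$, is taut. ∎

**Proof of (c) in genus one:** Regard $N$ as a flanged manifold, with $R_\pm=T_\pm$ and empty flange. Spin $F$ to obtain $W_1$. Its core is $N|F$, and its flange is a pair of half-open annuli. Move $Z_1\times I$ into the flange. Then $W_1$ has core $M$, and a connected flange of genus at least two.

Choose a non-separating curve $a\subset Z_1$, and spin $a\times I$ to obtain $W_2$. The two staircases are connected and have infinite genus. Both are attached to the old flange cut along $a$, which is connected. So $W_2$ is ample, with core $M$.

By (G1) and Proposition 5, $W_2$ has an admissible foliation of finite depth. By Proposition 4, so do $W_1$ and $N$. Gluing $T_+$ to $T_-$ gives a $C^\infty$ foliation of $S^3_0(K)$ of finite depth. Its closed leaves are coherently oriented parallel copies of a non-separating torus, so it is taut by (T). ∎

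We now show that some hypothesis on $K$ is needed. The mechanism is the familiar one of Kopell's lemma at a torus leaf (compare [CC1], [BNR]), and we claim no novelty for it.

**Proposition 7.** *If $K$ is an untwisted double of a hyperbolic knot $J$, then $S^3_0(K)$ has no $C^2$ taut foliation of finite depth.*

**Proof:** Zero surgery on one component of the Whitehead link turns the exterior of the other into a once-punctured torus bundle, whose monodromy is a Dehn twist. The manifold $S^3_0(K)$ is the union of this bundle and $X(J)$. Cutting along the torus swept out by the twisting curve gives
$$N=(P\times S^1)\cup X(J),$$
where $P$ is a pair of pants, and the fiber $f$ of $P\times S^1$ is glued to the longitude of $J$. The kernel of $H_1(T_+)\oplus H_1(T_-)\to H_1(N)$ is spanned by the two copies of $f$.

Suppose that the foliation exists. Its compact leaves are norm-minimizing [Th], so they are non-separating tori. By the torus decomposition just described, they are all parallel to the cutting torus. Their union is closed [Ha]. After discarding product regions, we obtain a foliation of $N$ whose only compact leaves are $T_+$ and $T_-$.

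Consider the holonomy of one of these tori. It is generated by two commuting germs $g,h$ on $[0,\epsilon)$, with no common fixed point near $0$ other than $0$. One of $g^{\pm1},h^{\pm1}$ is a contraction. For if $g$ fixes a small $x>0$, then the orbit of $x$ under $h$ or $h^{-1}$ decreases to a common fixed point, which must be $0$.

The other generator acts on the circle of orbits of this contraction. Its rotation number is rational, because all leaves are proper. Kopell's lemma [Kp] says that a $C^2$ germ which commutes with a $C^2$ contraction, and has fixed points arbitrarily near $0$, is the identity. So the holonomy group is infinite cyclic.

It follows that near $T_\pm$ there is a parallel transverse torus, foliated by circles of some slope $s_\pm$. Every interior leaf accumulates on $\partial N$, and so meets one of these two tori. Truncate $N$ along them.

An interior leaf of least depth becomes a compact surface with non-empty, coherently oriented boundary. By the homology computation, at least one of $s_\pm$ is $f$. Say $s_+=f$.

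Fill along $s_+$ and $s_-$, and cap off the leaves with disks. The resulting foliation is taut, since every leaf meets the core of a filling torus. Because $s_+$ is the fiber, the filled manifold is $S^3_0(J)\,\#\,Q$, where $Q$ is a union of two solid tori and contains the second core.

If $Q\neq S^3$, this is a non-trivial connected sum. If $Q=S^3$, the second core is a null-homotopic closed transversal. Both are impossible for a taut foliation [No], [Ro]. ∎

## §5. Concluding remarks

Among non-trivial knots, only those of genus one with trivial Alexander polynomial are left undecided by (c). Proposition 7 shows that some of them are true exceptions. Its proof depends on a reducible Dehn filling, which suggests the following.

**Question 1.** If $K$ has genus one and $S^3_0(K)$ has no smooth taut foliation of finite depth, must the manifold $N$ have a reducible filling along a null-homologous boundary slope?

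In genus one our foliation of $S^3_0(K)$ need not be transverse to the core of the surgery, so it does not give the conclusion of (b). Brittenham [Br1] asked what the equality of genus and free genus implies about depth. By (b), the smooth version of his question has a weak form that is open only in genus one.

**Question 2.** If $K$ has a free Seifert surface of genus one, does $X(K)$ have a smooth taut foliation of finite depth meeting the boundary in circles?

Finally, each use of Proposition 2 adds a level to the foliation without simplifying the core. We do not know whether any of these levels are really needed.

**Question 3.** Is there a knot of genus at least two whose least smooth depth is larger than its least $C^0$ depth?

## References

[Ag] I. Agol, *Criteria for virtual fibering*, J. Topol. **1** (2008), 269–284.

[AZ] I. Agol and Y. Zhang, *Guts in sutured decompositions and the Thurston norm*, preprint (2022).

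[Br1] M. Brittenham, *Free Seifert surfaces and disk decompositions*, arXiv:math/9910066.

[Br2] M. Brittenham, *Knots with unique minimal genus Seifert surface and depth of knots*, arXiv:math/0209138.

[BNR] M. Brittenham, R. Naimi and R. Roberts, *Graph manifolds and taut foliations*, J. Diff. Geom. **45** (1997), 446–470.

[CaC] A. Candel and L. Conlon, *Foliations I, II*, Amer. Math. Soc., 2000 and 2003.

[CC1] J. Cantwell and L. Conlon, *Smoothability of proper foliations*, Ann. Inst. Fourier **38** (1988), 219–244.

[CC2] J. Cantwell and L. Conlon, *Depth of knots*, Topology Appl. **42** (1991), 277–289.

[Ga1] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Diff. Geom. **18** (1983), 445–503.

[Ga2] D. Gabai, *Foliations and genera of links*, Topology **23** (1984), 381–394.

[Ga3] D. Gabai, *Foliations and the topology of 3-manifolds III*, J. Diff. Geom. **26** (1987), 479–536.

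[Ha] A. Haefliger, *Variétés feuilletées*, Ann. Scuola Norm. Sup. Pisa **16** (1962), 367–397.

[Ko] T. Kobayashi, *Example of hyperbolic knot which do not admit depth 1 foliation*, Kobe J. Math. **13** (1996), 209–221.

[Kp] N. Kopell, *Commuting diffeomorphisms*, Proc. Sympos. Pure Math. **14** (1970), 165–184.

[LR] T. Li and R. Roberts, *Taut foliations in knot complements*, Pacific J. Math. **269** (2014), 149–168.

[No] S. P. Novikov, *Topology of foliations*, Trans. Moscow Math. Soc. **14** (1965), 268–304.

[Ro] H. Rosenberg, *Foliations by planes*, Topology **7** (1968), 131–138.

[Th] W. Thurston, *A norm for the homology of 3-manifolds*, Mem. Amer. Math. Soc. **59** (1986), no. 339, 99–130.
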